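\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\let\d=\partial
\let\eps=\varepsilon
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\cP{{\mathcal P}}
\def\cQ{{\mathcal Q}}
\def\cR{{\mathcal R}}
\def\bE{{\mathbb E}}
\def\div{\operatorname{div}}
\def\curl{\operatorname{curl}}
\def\dr{\delta\!\rho}
\def\dv{\delta\!v}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\andf}{\quad\hbox{and}\quad}
\newcommand{\with}{\quad\hbox{with}\quad}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rmk}{Remark}[section]
\newtheorem{col}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Inhomogeneous flows with infinite energy]{Inhomogeneous Navier-Stokes equations with infinite energy: the sharp threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the incompressible Navier-Stokes equations with variable density in the plane. The density is only measurable, with values in an interval $[m,M]$ where $m>0$. The velocity is large and may have infinite energy. We show that its admissible behavior at infinity is governed by the number $\alpha=\frac4\pi\arctan\sqrt{m/M}$.

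If the initial velocity tends to zero at infinity and its squared $H^1$ norm on balls of radius $R$ is $O(R^\kappa)$ for some $\kappa<2\alpha$, then there is a global solution. It is unique in a large class of weak solutions. This covers all velocities in $W^1_p$ with $2<p<2/(1-\alpha)$.

The threshold is optimal. For a checkerboard density, infinitely many solutions start from rest with energy growth $R^{2\alpha}$, although their velocity and pressure gradient tend to zero at infinity.
\end{abstract}
\maketitle

\section*{Introduction}

In an incompressible fluid, the pressure carries information instantaneously over any distance. A Cauchy problem in the whole space therefore always contains a condition at infinity. Finite energy is the usual one, but it already excludes a plane vortex with nonzero circulation.

For homogeneous viscous fluids in the plane, this restriction was removed long ago. Global solutions exist for large velocities in scaling invariant spaces \cite{GP}, in weighted $L_2$ spaces \cite{FL}, and even for velocities that are just bounded \cite{GMS,Ze}; see the survey \cite{Ga}. The obstruction to uniqueness is well understood, too. It comes from the uniform flows $v=c(t)$ with pressure $-c'(t)\cdot x$, and it disappears if the pressure gradient tends to zero at infinity or the pressure grows sublinearly \cite{GR,GM}.

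Much less is known when the density varies. The vorticity no longer obeys a maximum principle. The pressure solves an elliptic equation whose coefficient is transported by the flow and may be discontinuous. To our knowledge, all the global results for large velocities and rough densities with large variations assume that the energy is finite.

This paper answers the question of how slowly the velocity may decay in that setting. We obtain:
\begin{itemize}
\item global existence for any density with values in $[m,M]$ and any large, locally $H^1$ velocity that vanishes at infinity and whose energy grows more slowly than an explicit power of the radius, depending only on $m/M$;
\smallskip
\item uniqueness among weak solutions with such a growth, with no assumption on their pressure or velocity gradient;
\smallskip
\item non-uniqueness from rest when that power is reached, however close $m/M$ is to $1$.
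\end{itemize}
The third item has no analogue for constant density. It shows that a mixture of two fluids may be set in motion from infinity by a pressure gradient that vanishes there.

\section{The results}

The equations under consideration read
\begin{equation}\label{INS}
\left\{\begin{array}{ll}
\rho_t+\div(\rho v)=0&\hbox{in }\ \R_+\times\R^2,\\[1ex]
(\rho v)_t+\div(\rho v\otimes v)-\Delta v+\nabla\Pi=0&\hbox{in }\ \R_+\times\R^2,\\[1ex]
\div v=0&\hbox{in }\ \R_+\times\R^2,
\end{array}\right.
\end{equation}
with $(\rho,v)|_{t=0}=(\rho_0,v_0)$. The viscosity has been set to $1$ by rescaling. We fix $0<m<M$ and always assume that $\rho_0$ is measurable with
\begin{equation}\label{eq:rho0}
m\le\rho_0\le M.
\end{equation}

By a \emph{weak solution} on $[0,T)$ we mean a density $\rho$ with values in $[m,M]$ and a divergence free field $v\in L_2(0,T;L_{2,loc})$ such that
$$
\begin{aligned}
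&\iint\rho\,(\Phi_t+v\cdot\nabla\Phi)\,dx\,dt+\int\rho_0\Phi(0)\,dx=0,\\
&\iint\bigl(\rho v\cdot(\phi_t+v\cdot\nabla\phi)+v\cdot\Delta\phi\bigr)dx\,dt+\int\rho_0v_0\cdot\phi(0)\,dx=0
\end{aligned}
$$
for all scalar $\Phi$ and divergence free $\phi$ in $C_c^\infty([0,T)\times\R^2)$.

The finite energy theory of \eqref{INS} is by now very complete. Weak solutions are constructed in the book by P.-L. Lions \cite{Li}, and smooth ones in \cite{LS,Da04}. Under Condition \eqref{eq:rho0} alone, M. Paicu, P. Zhang and Z. Zhang \cite{PZZ} proved global existence and uniqueness for $v_0\in H^s$ with $s>0$. R. Danchin \cite{Da25} reached a critical subspace of $L_2$, and T. Hao, F. Shao, D. Wei and Z. Zhang \cite{HSWZ} the whole of $L_2$ (see also \cite{Sk}). Vacuum is treated in \cite{DM19,PT}.

As regards infinite energy, J. Huang, M. Paicu and P. Zhang \cite{HPZ} obtained global solutions for large velocities in critical Besov spaces, when the density is close to a constant. The result of H. Abidi, G. Gui and P. Zhang \cite{AGZ} allows large variations of density, but requires $v_0\in L_2$. Note that a velocity that is homogeneous of degree $-s$ near infinity belongs to no critical space if $s<1$. For the inviscid system, local solutions with velocity in $W^1_4$ are constructed in \cite{DF}.

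\medbreak
Our results involve the two numbers
\begin{equation}\label{eq:alpha}
\alpha:=\frac4\pi\arctan\sqrt{\frac mM}\in(0,1)\andf p_*:=\frac2{1-\alpha}\cdot
\end{equation}
The first one is the optimal H\"older exponent found by L. Piccinini and S. Spagnolo \cite{PS} for the plane equation $\div(\sigma\nabla h)=0$ with $m\le\sigma\le M$.

We set $\jb x:=(1+|x|^2)^{1/2}$ and $\dot v:=v_t+v\cdot\nabla v$. For $\kappa\in(0,2)$ and $y\in\R^2$, let
$$
|f|_y:=\biggl(\int_{\R^2}|f(x)|^2\jb{x-y}^{-\kappa}dx\biggr)^{1/2}\andf\|f\|_{X_\kappa}:=\sup_{y\in\R^2}|f|_y.
$$

\begin{thm}\label{thm:global}
Let $\rho_0$ satisfy \eqref{eq:rho0}. Let $v_0\in H^1_{loc}(\R^2)$ be divergence free and such that, for some $\kappa_0\in(0,2\alpha)$,
\begin{equation}\label{eq:v0}
\sup_{y\in\R^2,\,R\ge1}R^{-\kappa_0}\|v_0\|_{H^1(B(y,R))}^2<\infty\andf\lim_{|y|\to\infty}\|v_0\|_{H^1(B(y,1))}=0.
\end{equation}
Fix $\kappa\in(\kappa_0,2\alpha)$. Then System \eqref{INS} has a global weak solution such that, for all $T>0$,
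\begin{equation}\label{eq:reg}
\begin{array}{c}
v,\ \nabla v,\ \sqrt t\,\dot v,\ t\,\nabla\dot v\in L_\infty(0,T;X_\kappa),\qquad t^{3/4}v\in L_\infty(0,T;C^{1,1/2}(\R^2)),\\[1ex]
\displaystyle\sup_y\int_0^T\bigl(|v_t|_y^2+|\nabla^2v|_y^2+|\nabla\Pi|_y^2\bigr)dt<\infty.
\end{array}
\end{equation}
\end{thm}

Uniqueness holds in a much larger class than \eqref{eq:reg}.

\begin{thm}\label{thm:uniq}
Let $(\rho_0,v_0)$ be as in Theorem \ref{thm:global}, and let $(\rho,v)$ be a weak solution on $[0,T)$ with those data. Assume that, for some $p>2$ and $\kappa_1<2\alpha$,
\begin{equation}\label{eq:class}
\sup_y\|v\|_{L_\infty(0,T;L_p(B(y,1)))}<\infty\andf\sup_{R\ge1}R^{-\kappa_1}\int_0^T\!\!\int_{B(0,R)}|v|^2dx\,dt<\infty.
\end{equation}
Then $(\rho,v)$ coincides on $[0,T)$ with the solution of Theorem \ref{thm:global}.
\end{thm}

The value $2\alpha$ cannot be reached.

\begin{thm}\label{thm:sharp}
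Let $\rho_0=M$ on $\{|x_1|>|x_2|\}$ and $\rho_0=m$ elsewhere, and let $v_0=0$. There exist $\eps_0>0$ and $\gamma>0$ with the following property. For every $c\in C^\infty([0,1])$ with $c(0)=0$ and $|c'|\le\eps_0$, System \eqref{INS} has a weak solution on $[0,1)$ such that
\begin{gather}
\sup_{t,\,y,\,R\ge1}R^{-2\alpha}\|v(t)\|^2_{H^1(B(y,R))}<\infty,\qquad\lim_{R\to\infty}R^{-2\alpha}\int_{B(0,R)}|v(t)|^2dx=\gamma\,c(t)^2,\label{eq:sharp1}\\
\lim_{|y|\to\infty}\Bigl(\sup_t\|v(t)\|_{H^1(B(y,1))}+\|\nabla\Pi\|_{L_2((0,1)\times B(y,1))}\Bigr)=0.\label{eq:sharp2}
\end{gather}
Given $p>p_*$, we also have $v\in L_\infty(0,1;L_p(\R^2))$ if $\eps_0$ is small enough.
\end{thm}

\begin{rmk}
The solutions of Theorem \ref{thm:sharp} are obtained as limits of smooth finite energy flows, driven by forces of size $O(n^{\alpha-1})$ supported in $\{|x|\ge n\}$. Hence they cannot be discarded by a selection rule that is stable under uniformly small forces.
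\end{rmk}

\begin{rmk}
If $M=3m$, then $\alpha=2/3$ and $p_*=6$. We have $p_*\to\infty$ when $M/m\to1$, and $p_*\to2$ when $M/m\to\infty$. Optimality refers to the class of all densities satisfying \eqref{eq:rho0}; a particular density may allow a faster growth.
\end{rmk}

Let us explain how the proofs go. The weighted energy inequality used for homogeneous fluids is of no help here. Indeed, the pressure contains a term involving $(\rho v)_t$, and its flux is not of lower order. We work one level higher, and test the momentum equation by a localization of $v_t$. The pressure flux through a circle then becomes the very quantity that was estimated in \cite{PS}. There is one difference: owing to viscosity, the circulation of $\rho v_t$ along circles does not vanish. We therefore average over thin annuli, which leads to a Wirtinger inequality with two weights, but with the same constant $\alpha$. The outcome is a weighted estimate for the Stokes system that holds for \emph{any} coefficient $\rho(t,x)$ with values in $[m,M]$.

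That generality is what gives global bounds. Following C. Calder\'on \cite{Ca}, we split $v_0$ into a small part and a finite energy part. The small part is evolved with the true density, seen as a given measurable coefficient. Its estimate thus does not depend on the size of the other part, which in turn satisfies an energy inequality.

Next, we bound $\dot v$ by means of time weights, as in \cite{Ho95,DM19,DM23}, and deduce that the flow is Lipschitz. For uniqueness, we measure the difference of the densities in $H^{-1}$ and that of the velocities in $L_2$ of space and time. This choice is due to D. Hoff \cite{Ho06}. It was combined with time weighted bounds on $\dot v$ by R. Danchin and P.B. Mucha \cite{DM23}, and used for \eqref{INS} in \cite{PT}. Here, the backward dual problem of those papers is replaced by our Stokes estimate, applied to the time primitive of the difference.

Finally, the solutions of Theorem \ref{thm:sharp} are perturbations of $c(t)\nabla^\perp h$, where $h$ is the extremal function of \cite{PS}.

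\medbreak
Here are some concrete consequences.

\begin{col}
Let $\rho_0$ satisfy \eqref{eq:rho0} and let $v_0$ be divergence free.
\begin{enumerate}
\item Theorem \ref{thm:global} applies if $|v_0|+|\nabla v_0|\le C\jb x^{-s}$ for some $s>1-\alpha$.
\item It applies if $v_0\in W^1_p(\R^2)$ with $2<p<p_*$. Any weak solution with velocity in $L_\infty(0,T;L_p)$ then coincides with the solution it provides. This is false for $p>p_*$.
\item In both cases, if $\rho_0$ is piecewise constant with $C^{1,1/2}$ interfaces, bounded or not, then so is $\rho(t)$ for all $t>0$.
\end{enumerate}
\end{col}
\begin{proof}
In the first case, one may assume that $s<1$ and take $\kappa_0=2-2s$. In the second one, H\"older's inequality gives \eqref{eq:v0} and \eqref{eq:class} with the exponent $2-4/p<2\alpha$, and the last claim follows from Theorem \ref{thm:sharp}. By \eqref{eq:reg}, the flow of $v$ is a $C^{1,1/2}$ diffeomorphism. Since it transports $\rho$, we get the third item.
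\end{proof}

We have not tried to lower the local regularity of $v_0$, and the following problem is left open.

\smallbreak\noindent{\it {\bf Question.} Does global well-posedness hold for all $v_0\in L_p(\R^2)$ with $2<p<p_*$?}

\medbreak
Section \ref{s:reg} contains the a priori estimates. Theorems \ref{thm:global}, \ref{thm:uniq} and \ref{thm:sharp} are proved in Sections \ref{s:ex}, \ref{s:uniq} and \ref{s:sharp}, respectively. The two inequalities that produce the exponent $\alpha$ are established in the appendix.

\section{Weighted estimates}\label{s:reg}

In this section, $\kappa\in(0,2\alpha)$ is fixed and constants may depend on $m$, $M$ and $\kappa$, but never on $y$. We write $\|\cdot\|_r$ for the norm of $L_r(\R^2)$, $\nabla^\perp:=(-\d_2,\d_1)$, and
$$
|u|_{k,y}^2:=\sum_{j\le k}|\nabla^ju|_y^2,\qquad\|u\|_{ul}:=\sup_\xi\|u\|_{H^1(B(\xi,1))}.
$$
For time dependent fields, we set
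$$
E_y(u,T)^2:=\sup_{[0,T]}|u|_{1,y}^2+\int_0^T\bigl(|u_t|_y^2+|\nabla^2u|_y^2\bigr)dt\andf E(u,T):=\sup_yE_y(u,T).
$$

Three standard facts will be used repeatedly. First, for any fixed $L>0$,
\begin{equation}\label{eq:loc}
|f|_y^2\approx\int_{\R^2}\|f\|_{L_2(B(\xi,L))}^2\jb{\xi-y}^{-\kappa}d\xi.
\end{equation}
If $L\ge1$, the integral may be replaced by a sum over $\Z^2$. Thus $\|u\|_{ul}\le C\sup_y|u|_{1,y}$, and Sobolev embeddings on unit balls give
\begin{equation}\label{eq:prod}
|a\cdot\nabla u|_y+|u\cdot\nabla a|_y\le C\|a\|_{ul}\,|u|_{2,y}.
\end{equation}
The same inequality holds without weight.

Second, if $\div u=0$ and $-\Delta u+\nabla q=g$, then for $r=2,4$,
\begin{equation}\label{eq:int}
\|u\|_{W^2_r(B(\xi,1))}+\|\nabla q\|_{L_r(B(\xi,1))}\le C\bigl(\|g\|_{L_r(B(\xi,2))}+\|u\|_{L_2(B(\xi,2))}\bigr).
\end{equation}
This is interior regularity for the equations $-\Delta\curl u=\curl g$ and $\Delta u=\nabla^\perp\curl u$.

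Third, as $\kappa<2$, the weights $\jb{x-y}^{\pm\kappa}$ are in the Muckenhoupt class $A_2$. Hence the maximal operator and the Riesz transforms are bounded on the corresponding $L_2$ spaces \cite[Chap. V]{St}. So are the Leray projector $\cP$ and $\cQ:={\rm Id}-\cP$.

\subsection{The Stokes system with a measurable density}

We consider
\begin{equation}\label{eq:stokes}
\sigma u_t-\Delta u+\nabla q=f,\qquad\div u=0\qquad\hbox{in }\ (0,T)\times\R^2,
\end{equation}
where $\sigma=\sigma(t,x)$ is any measurable function with values in $[m,M]$.

\begin{prop}\label{p:stokes}
Let $u$ solve \eqref{eq:stokes}. Assume that $|u|_y$, $|u_t|_y$ and $|f|_y$ are in $L_2(0,T)$, and that $|u(0)|_{1,y}$ is finite. Then
\begin{equation}\label{eq:main}
E_y(u,T)^2+\int_0^T|\nabla q|_y^2\,dt\le Ce^{CT}\biggl(|u(0)|_{1,y}^2+\int_0^T|f|_y^2\,dt\biggr).
\end{equation}
\end{prop}
\begin{proof}
We may take $y=0$. By \eqref{eq:loc} and \eqref{eq:int},
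\begin{equation}\label{eq:H2}
|u|_{2,0}+|\nabla q|_0\le C\bigl(|u_t|_0+|f|_0+|u|_0\bigr).
\end{equation}
In particular, $u$ is locally in $L_2(H^2)\cap H^1(L_2)$, which justifies the computations below.

\subsubsection*{Step 1: A local inequality}
Let $\eps\in(0,1)$. Choose a smooth nonincreasing function $\chi$ that equals $1$ on $(-\infty,0]$ and $0$ on $[\eps,\infty)$. For $R\ge1$, set
\begin{equation}\label{eq:chi}
\chi_R(x):=\chi\bigl(\log(|x|/R)\bigr)\andf A_R:=\{R<|x|<e^\eps R\}.
\end{equation}
At a fixed time, write $u_t=\nabla^\perp\zeta$, and let $\bar\zeta$ be the constant given by Lemma \ref{l:flux}. The field
$$
\phi:=\nabla^\perp\bigl(\chi_R(\zeta-\bar\zeta)\bigr)=\chi_Ru_t+(\zeta-\bar\zeta)\nabla^\perp\chi_R
$$
is divergence free, compactly supported and in $L_2$. Testing \eqref{eq:stokes} by $\phi$ removes the pressure, and gives
\begin{multline*}
\int\sigma|u_t|^2\chi_R+\frac12\frac d{dt}\int|\nabla u|^2\chi_R=-\int\sigma(\zeta-\bar\zeta)\nabla\zeta\cdot\nabla\chi_R+\int f\cdot\phi\\
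-\int(\nabla\chi_R\cdot\nabla u)\cdot u_t-\int\nabla u:\nabla\bigl((\zeta-\bar\zeta)\nabla^\perp\chi_R\bigr).
\end{multline*}
We bound the first term on the right by \eqref{eq:flux1}. For the other three, we use $|\nabla^j\chi_R|\le C_\eps R^{-j}$, Inequality \eqref{eq:flux2} and Young's inequality. This yields
\begin{multline}\label{eq:local}
\int\sigma|u_t|^2\chi_R+\frac12\frac d{dt}\int|\nabla u|^2\chi_R\le\Bigl(\frac1{2\alpha}+\frac\eps2\Bigr)\int\sigma|u_t|^2R\,\d_R\chi_R+\frac M2\int_{A_R}|u_t|^2\\
+\eps\int_{B(0,3R)}|u_t|^2+C_\eps\int_{B(0,3R)}\bigl(|f|^2+|\nabla u|^2\bigr).
\end{multline}

\subsubsection*{Step 2: Averaging over the radius}
Let $d\mu(R):=\kappa R^{-\kappa-1}dR$ on $[1,\infty)$, and $w:=\int\chi_R\,d\mu$. Then $w\approx\jb x^{-\kappa}$, uniformly in $\eps$. An integration by parts in $R$ gives
$$
\int R\,\d_R\chi_R\,d\mu=\kappa(w-\chi_1)\le\kappa w.
$$
Besides, with $C$ independent of $\eps$,
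$$
\int1_{A_R}\,d\mu\le C\eps w\andf\int1_{B(0,3R)}\,d\mu\le Cw.
$$
Integrating \eqref{eq:local} with respect to $\mu$, we thus obtain
$$
\Bigl(1-\frac\kappa{2\alpha}-C\eps\Bigr)\int\sigma|u_t|^2w+\frac12\frac d{dt}\int|\nabla u|^2w\le C_\eps\int\bigl(|f|^2+|\nabla u|^2\bigr)w.
$$
Since $\kappa<2\alpha$, we can fix $\eps$ so that the first factor is positive. We add the inequality $\frac d{dt}\int|u|^2w\le2\int|u||u_t|w$, absorb $u_t$, and apply Gronwall's lemma. Together with \eqref{eq:H2}, this gives \eqref{eq:main}.
\end{proof}

We also need the unweighted theory. Let $\bE_T$ be the space of divergence free fields in $H^1(0,T;L_2)\cap L_2(0,T;H^2)$. Testing \eqref{eq:stokes} by $u_t$ and using $\Delta u=\cP(\sigma u_t-f)$ gives
\begin{equation}\label{eq:unw}
\|u\|_{\bE_T}+\sup_{[0,T]}\|u\|_{H^1}\le C_T\bigl(\|u(0)\|_{H^1}+\|f\|_{L_2((0,T)\times\R^2)}\bigr).
\end{equation}
By the method of continuity, starting from $\sigma\equiv m$, System \eqref{eq:stokes} is therefore uniquely solvable in $\bE_T$ for any divergence free $u(0)\in H^1$ and any $f\in L_2((0,T)\times\R^2)$.

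\subsection{Sobolev estimates for the velocity}

Until the end of this section, $(\rho,v)$ is a \emph{smooth solution} of \eqref{INS} on $[0,T]$. By this we mean that $m\le\rho\le M$ and that $\rho-m$, $v$ and $\nabla\Pi$ belong to $C^\infty([0,T];H^s)$ for all $s$.

\begin{prop}\label{p:H1}
There exists $\delta=\delta(T)>0$ with the following property. If $v_0=a_0+b_0$, where $a_0,b_0\in H^1$ are divergence free and $\sup_y|a_0|_{1,y}\le\delta$, then $E(v,T)$ is bounded by a constant depending only on $T$ and on a bound for $\|b_0\|_{H^1}$.
\end{prop}
\begin{proof}
\emph{Step 1: The small part.} Keeping the density $\rho$ of the given solution, we solve
\begin{equation}\label{eq:a}
\rho(a_t+a\cdot\nabla a)-\Delta a+\nabla q=0,\qquad\div a=0,\qquad a(0)=a_0.
\end{equation}
Let $a^0:=0$. Let $a^{j+1}\in\bE_T$ be the solution of \eqref{eq:stokes} with $\sigma=\rho$, $f=-\rho\,a^j\cdot\nabla a^j$ and initial value $a_0$. Proposition \ref{p:stokes} and \eqref{eq:prod} imply that
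$$
E(a^{j+1},T)\le C_T\bigl(\delta+E(a^j,T)^2\bigr).
$$
Hence $E(a^j,T)\le2C_T\delta\le1$ for all $j$, if $\delta$ is small enough. Then \eqref{eq:unw} and the unweighted form of \eqref{eq:prod} give
$$
\|a^{j+1}-a^j\|_{\bE_T}\le C'_T\,\delta\,\|a^j-a^{j-1}\|_{\bE_T}.
$$
Taking $\delta$ smaller if need be, we get a solution $a\in\bE_T$ of \eqref{eq:a} with $E(a,T)\le1$. In particular, $\|a(t)\|_{ul}\le C$.

\smallbreak\noindent\emph{Step 2: The finite energy part.} The field $b:=v-a$ belongs to $\bE_T$ and satisfies
\begin{equation}\label{eq:b}
\rho(b_t+v\cdot\nabla b)-\Delta b+\nabla(\Pi-q)=-\rho\,b\cdot\nabla a,\qquad b(0)=b_0.
\end{equation}
We test by $b$, and use the mass equation and Ladyzhenskaya's inequality on unit balls:
$$
\frac12\frac d{dt}\int\rho|b|^2+\|\nabla b\|_2^2\le M\int|b|^2|\nabla a|\le C\|a\|_{ul}\|b\|_2\|b\|_{H^1}.
$$
Therefore
\begin{equation}\label{eq:benergy}
\sup_{[0,T]}\|b\|_2^2+\int_0^T\|\nabla b\|_2^2\,dt\le C_T\|b_0\|_2^2.
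\end{equation}
Next, testing \eqref{eq:b} by $b_t$ and using the equation to bound $\Delta b$, we get for some $c>0$,
$$
\frac d{dt}\|\nabla b\|_2^2+c\bigl(\|b_t\|_2^2+\|\nabla^2b\|_2^2\bigr)\le C\bigl(\|b\cdot\nabla b\|_2^2+\|a\cdot\nabla b\|_2^2+\|b\cdot\nabla a\|_2^2\bigr).
$$
The inequalities of Ladyzhenskaya and Agmon, applied on unit balls for the terms that contain $a$, give
$$
\|b\cdot\nabla b\|_2^2\le C\|b\|_2\|\nabla b\|_2^2\|\nabla^2b\|_2,\qquad\|a\cdot\nabla b\|_2^2+\|b\cdot\nabla a\|_2^2\le C\|b\|_{H^1}\|b\|_{H^2}.
$$
Consequently,
$$
\frac d{dt}\|\nabla b\|_2^2+\frac c2\bigl(\|b_t\|_2^2+\|\nabla^2b\|_2^2\bigr)\le C\bigl(1+\|b\|_2^2\|\nabla b\|_2^2\bigr)\|b\|_{H^1}^2.
$$
By \eqref{eq:benergy} and Gronwall's lemma, $b$ is bounded in $\bE_T\cap L_\infty(0,T;H^1)$ in terms of $T$ and $\|b_0\|_{H^1}$. Since the weights are at most $1$, this bounds $E(b,T)$, and thus $E(v,T)$.
\end{proof}

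\subsection{Estimates for the convective derivative}

\begin{prop}\label{p:dot}
If $E(v,T)\le N$ with $N\ge1$, then for all $t\in(0,T]$,
$$
\sqrt t\,\|\dot v(t)\|_{X_\kappa}+t\,\|\nabla\dot v(t)\|_{X_\kappa}+t^{3/4}\|v(t)\|_{C^{1,1/2}}\le C(N,T).
$$
\end{prop}
\begin{proof}
It suffices to prove the bound for $t\le\tau$, where $\tau\le1$ depends only on $N$. Indeed, for $t>\tau$, one may take $t-\tau$ as the initial time. For $\tau\le\min(1,T)$, set
$$
Z=Z(\tau):=N+\sup_{0<t\le\tau}\bigl(\sqrt t\,\|\dot v\|_{X_\kappa}+t\,\|\nabla\dot v\|_{X_\kappa}\bigr).
$$
This function is continuous, and tends to $N$ when $\tau\to0$.

\smallbreak\noindent\emph{Step 1: Bounds in terms of $Z$.} For $2\le r\le\infty$, let
$$
[g]_r:=\sup_y\biggl(\int\|g\|_{L_r(B(\xi,1))}^2\jb{\xi-y}^{-\kappa}d\xi\biggr)^{1/2}.
$$
Then $[g]_2\approx\|g\|_{X_\kappa}$, and $[g]_r$ controls the $L_r$ norm of $g$ on every unit ball. Hence H\"older's inequality holds for these norms, up to a constant. Moreover,
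$$
[g]_4^2\le C[g]_2\bigl([g]_2+[\nabla g]_2\bigr)\andf[g]_\infty\le C\bigl([g]_4+[\nabla g]_4\bigr).
$$
Applying \eqref{eq:int} to the equation $-\Delta v+\nabla\Pi=-\rho\dot v$, we get for $t\le\tau$,
\begin{equation}\label{eq:Z}
\begin{gathered}
[\nabla^2v]_2\le CZt^{-1/2},\qquad[\dot v]_4+[\nabla^2v]_4+[\nabla\Pi]_4\le CZt^{-3/4},\\
[v]_\infty+[\nabla v]_4\le CZt^{-1/4},\qquad[v_t]_4\le[\dot v]_4+C[v]_\infty[\nabla v]_4\le CZ^2t^{-3/4}.
\end{gathered}
\end{equation}
As $W^2_4$ embeds in $C^{1,1/2}$ on unit balls, it only remains to bound $Z$.

\smallbreak\noindent\emph{Step 2: The gradient part of $\dot v$.} We have $\cQ\dot v=\cQ(v\cdot\nabla v)$ and $\div\dot v=\d_iv^j\d_jv^i$. The boundedness of the Riesz transforms and \eqref{eq:Z} give
\begin{equation}\label{eq:Q}
\|\cQ\dot v\|_{X_\kappa}\le CZ^2t^{-1/4}\andf\|\nabla\cQ\dot v\|_{X_\kappa}\le C[\nabla v]_4^2\le CZ^2t^{-1/2}.
\end{equation}
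Since $\div(v\cdot\nabla v_t)=\div(v_t\cdot\nabla v)$, we also have $\d_t\cQ\dot v=2\cQ(v_t\cdot\nabla v)$.

\smallbreak\noindent\emph{Step 3: The divergence free part of $\dot v$.} Applying $\d_t+v\cdot\nabla$ to the momentum equation gives
$$
\rho(\d_t\dot v+v\cdot\nabla\dot v)-\Delta\dot v+\nabla\dot\Pi=F:=\d_j\Pi\,\nabla v^j-\Delta v\cdot\nabla v-2\d_kv\cdot\nabla\d_kv.
$$
As $\Delta\cQ\dot v$ is a gradient, the field $u:=\cP\dot v$ solves \eqref{eq:stokes} with $\sigma=\rho$ and
$$
f=F-\rho\,v\cdot\nabla\dot v-2\rho\,\cQ(v_t\cdot\nabla v).
$$
By \eqref{eq:Z},
$$
\|f\|_{X_\kappa}\le C[\nabla v]_4\bigl([\nabla^2v]_4+[\nabla\Pi]_4+[v_t]_4\bigr)+C[v]_\infty[\nabla\dot v]_2\le CZ^3t^{-5/4}.
$$
Furthermore, \eqref{eq:prod} ensures that $\int_0^\tau|u|_y^2\,dt\le C\int_0^\tau|\dot v|_y^2\,dt\le CN^4$.

Now, $tu$ vanishes at $t=0$ and solves \eqref{eq:stokes} with right-hand side $tf+\rho u$. So Proposition \ref{p:stokes} gives
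$$
E(tu,\tau)\le C\bigl(N^2+\tau^{1/4}Z^3\bigr).
$$
This controls $t|\nabla u|_y$. It also controls $\sqrt t\,|u|_y$, because $t|u(t)|_y^2\le\int_0^t|\d_s(su)|_y^2\,ds$. Adding \eqref{eq:Q}, we find that, for some $C_0\ge1$,
$$
Z\le C_0\bigl(N^2+\tau^{1/4}Z^3\bigr).
$$
By continuity, $Z\le2C_0N^2$ as long as $\tau^{1/4}(2C_0N^2)^3<N^2$.
\end{proof}

\section{The proof of existence}\label{s:ex}

We approximate the data by smooth compactly supported ones, and use the following classical result (see \cite{Da04}, and \cite{LS} for bounded domains).

\begin{thm}\label{thm:smooth}
Let $\rho_0$ satisfy \eqref{eq:rho0}. Assume that $\rho_0-m$ and $v_0$ are in $C_c^\infty(\R^2)$ with $\div v_0=0$, and let $f\in C_c^\infty([0,T]\times\R^2)$. Then System \eqref{INS}, with $\rho f$ on the right-hand side of the momentum equation, has a unique smooth solution on $[0,T]$.
\end{thm}

We fix $\eta\in C_c^\infty(B(0,2))$ with $0\le\eta\le1$ and $\eta=1$ on $B(0,1)$, and set $\eta_R:=\eta(\cdot/R)$. We denote by $j_n$ the standard radial nonnegative mollifier supported in $B(0,1/n)$.

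\subsubsection*{Step 1: Truncation of the velocity}
Write $v_0=\nabla^\perp\psi$, where $\psi\in H^2_{loc}$ and $\psi(0)=0$. By \eqref{eq:v0}, the oscillation of $\psi$ on unit balls is bounded. By Poincar\'e's inequality, its mean values on two nested balls with comparable radii $r\ge1$ differ by $O(r^{\kappa_0/2})$. Summing over dyadic radii, we get
$$
|\psi(x)|\le C\jb x^{\kappa_0/2}.
$$
For $R\ge2$, let $S_R:=\nabla^\perp(\eta_R\psi)$, so that
$$
v_0-S_R=(1-\eta_R)v_0-\psi\nabla^\perp\eta_R.
$$
In this field and its gradient, the terms that contain $v_0$ or $\nabla v_0$ are supported in $\{|x|\ge R\}$. Those that contain $\psi$ are $O(R^{\kappa_0/2-1})$ and supported in $B(0,2R)$. Hence, for all $y$ and $r\ge1$,
$$
\|v_0-S_R\|_{H^1(B(y,r))}^2\le C\min\bigl(r^{\kappa_0},\,\omega(R)\,r^2\bigr),
$$
where
$$
\omega(R):=R^{\kappa_0-2}+\sup_{|\xi|\ge R-1}\|v_0\|_{H^1(B(\xi,1))}^2
$$
tends to $0$ when $R\to\infty$. Since $\kappa>\kappa_0$, it follows that
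\begin{equation}\label{eq:tail}
\sup_y|v_0-S_R|_{1,y}^2\le C\sum_{k\ge0}2^{-k\kappa}\min\bigl(2^{k\kappa_0},\,\omega(R)4^k\bigr)\longrightarrow0\quad\hbox{as }\ R\to\infty.
\end{equation}

\subsubsection*{Step 2: Uniform bounds}
Let $(\rho^n,v^n)$ be the global smooth solution of \eqref{INS} with data
\begin{equation}\label{eq:approx}
\rho_0^n:=m+\eta_{3n}\,(j_n*\rho_0-m)\andf v_0^n:=j_n*S_n.
\end{equation}
Fix $T>0$, and let $\delta$ be given by Proposition \ref{p:H1}. By \eqref{eq:tail}, there is some $R$ such that $\sup_y|S_n-S_R|_{1,y}\le\delta$ for all $n\ge R$. We split
$$
v_0^n=j_n*(S_n-S_R)+j_n*S_R.
$$
Convolution with $j_n$ does not increase translation invariant norms. So the first term satisfies the smallness condition of Proposition \ref{p:H1}, and the second one is bounded in $H^1$. Therefore $E(v^n,T)$ is bounded independently of $n$. By Proposition \ref{p:dot} and \eqref{eq:int}, the same holds for all the norms in \eqref{eq:reg}.

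\subsubsection*{Step 3: Passing to the limit}
The sequence $(v^n)$ is bounded in $H^1_{loc}([0,\infty)\times\R^2)$. Up to extraction, $v^n\to v$ strongly in $L_{2,loc}([0,\infty)\times\R^2)$, and $\rho^n\rightharpoonup\rho$ weakly $*$ in $L_\infty$. Moreover, $\rho_0^n\to\rho_0$ almost everywhere and $v_0^n\to v_0$ in $L_{2,loc}$. This is enough to pass to the limit in the weak formulation.

We also have $\dot v^n\rightharpoonup\dot v$ in the sense of distributions, so that the bounds on $v$ in \eqref{eq:reg} follow by lower semicontinuity. Finally, as $v$ is locally $H^1$ in space and time, the mass equation allows us to write the momentum equation as
\begin{equation}\label{eq:strong}
\rho\dot v-\Delta v+\nabla\Pi=0,
\end{equation}
which gives the bound on $\nabla\Pi$. Theorem \ref{thm:global} is proved.\qed

\section{The proof of uniqueness}\label{s:uniq}

Let $(\bar\rho,\bar v)$ be a solution given by Theorem \ref{thm:global}, and let $(\rho,v)$ be as in Theorem \ref{thm:uniq}. We set
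$$
\dr:=\rho-\bar\rho,\qquad\dv:=v-\bar v\andf\dot{\bar v}:=\bar v_t+\bar v\cdot\nabla\bar v.
$$
Increasing $\kappa$ if necessary, we assume that $\kappa_1<\kappa<2\alpha$. Then $|\dv|_0$ belongs to $L_2(0,T)$. We may also assume that $p\le4$, and we define $r\in[4,\infty)$ by $\frac1r=\frac12-\frac1p\cdot$ From \eqref{eq:reg}, we only retain that, on $(0,T)$,
\begin{equation}\label{eq:bar}
\|\bar v\|_{ul}+t\,\|\dot{\bar v}\|_{ul}+t^{3/4}\|\bar v\|_{W^1_\infty}\le C.
\end{equation}
Here, constants may depend on $T$ and on the two solutions. We set $B_k:=B(k,1)$ for $k\in\Z^2$.

\subsubsection*{Step 1: The difference of the densities}
We have
$$
\dr_t+\div(\dr\,\bar v)=-\div(\rho\,\dv),\qquad\dr|_{t=0}=0.
$$
Let $Y_{s,t}$ be the flow of $\bar v$ from time $s$ to time $t$. It preserves the measure. By \eqref{eq:bar}, its Lipschitz constant is bounded, and $|Y_{s,t}(x)-x|\le L-1$ for some constant $L$. Given $\Phi\in C_c^\infty(B_k)$, the function $(s,x)\mapsto\Phi(Y_{s,t}(x))$ is, after mollification, an admissible test function. We get
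$$
\int\dr(t)\,\Phi\,dx=\int_0^t\!\!\int\rho\,\dv\cdot\nabla(\Phi\circ Y_{s,t})\,dx\,ds.
$$
Hence, for all $\Phi\in H^1_0(B_k)$,
\begin{equation}\label{eq:dr}
\biggl|\int\dr(t)\,\Phi\,dx\biggr|\le C\|\nabla\Phi\|_2\int_0^t\|\dv\|_{L_2(B(k,L))}\,ds.
\end{equation}

\subsubsection*{Step 2: The difference of the velocities}
Let $\phi\in C_c^\infty(\R^2)$ be divergence free. Since $\bar v$ is locally $H^1$ in space and time, we may test the mass equation for $\rho$ by $\bar v\cdot\phi$. We subtract the result from the momentum equation for $(\rho,v)$, and use \eqref{eq:strong} for $(\bar\rho,\bar v)$. Setting $W(t):=\int_0^t\dv\,ds$, we obtain for almost every $t$,
\begin{equation}\label{eq:W}
\int\bigl(\rho\,W_t\cdot\phi-W\cdot\Delta\phi\bigr)dx=\int_0^t\jb{F(s),\phi}\,ds,
\end{equation}
where
$$
\jb{F,\phi}:=\int\Bigl(\rho\,\dv\cdot(v\cdot\nabla\phi)-\rho\,(\dv\cdot\nabla\bar v)\cdot\phi-\dr\,\dot{\bar v}\cdot\phi\Bigr)dx.
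$$

Let us bound $\jb{F,\phi}$ for any $\phi\in C_c^\infty$, divergence free or not. Take a smooth partition of unity $(\vartheta(\cdot-k))_{k\in\Z^2}$ with $\vartheta$ supported in $B(0,1)$. The first two terms are handled by H\"older's inequality on $B_k$, together with \eqref{eq:class}, \eqref{eq:bar} and the embedding $W^1_r(B_k)\hookrightarrow L_\infty(B_k)$. For the third one, we use \eqref{eq:dr} and
$$
\|\vartheta(\cdot-k)\,\dot{\bar v}\cdot\phi\|_{H^1}\le C\|\dot{\bar v}\|_{ul}\|\phi\|_{W^1_r(B_k)}\le Ct^{-1}\|\phi\|_{W^1_r(B_k)}.
$$
We find that
$$
|\jb{F(t),\phi}|\le C\sum_kd_k(t)\|\phi\|_{W^1_r(B_k)},
$$
with
$$
d_k(t):=\|\dv(t)\|_{L_2(B_k)}+\frac1t\int_0^t\|\dv\|_{L_2(B(k,L))}\,ds.
$$
Set $d^2:=\sum_k\jb k^{-\kappa}d_k^2$. Hardy's inequality and \eqref{eq:loc} give
\begin{equation}\label{eq:hardy}
\int_0^\tau d^2\,dt\le C\int_0^\tau|\dv|_0^2\,dt\quad\hbox{for all }\ \tau\le T.
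\end{equation}
Denote by $|\cdot|_*$ and $|\cdot|_{2,*}$ the $L_2$ and $H^2$ norms with the dual weight $\jb x^\kappa$. On each $B_k$, we have $\|\phi\|_{W^1_r}\le C\|\phi\|_{L_2}^{1/r}\|\phi\|_{H^2}^{1-1/r}$. Hence
\begin{equation}\label{eq:F}
|\jb{F(t),\phi}|\le C\,d(t)\,|\phi|_*^{1/r}\,|\phi|_{2,*}^{1-1/r}.
\end{equation}
By density, $F(t)$ extends to all $\phi$ such that $|\phi|_{2,*}$ is finite.

\subsubsection*{Step 3: Removing the source term}
Let $\lambda\ge1$ and $\phi=(\lambda-\Delta)^{-1}g$. Then $\lambda|\phi|$ is dominated by the maximal function of $g$, and $\Delta\phi=\lambda\phi-g$. So we have
$$
\lambda|\phi|_*+|\phi|_{2,*}\le C|g|_*.
$$
By \eqref{eq:F}, the relation $\int V(t)\cdot g\,dx=\jb{F(t),(\lambda-\Delta)^{-1}g}$ thus defines a field $V(t)$ such that
\begin{equation}\label{eq:V}
|V(t)|_0\le C\lambda^{-1/r}d(t).
\end{equation}
Let $W_1(t):=\int_0^t\cP V\,ds$. For divergence free $\phi$, the right-hand side of \eqref{eq:W} equals $\int W_1\cdot(\lambda\phi-\Delta\phi)\,dx$. Consequently, $W_2:=W-W_1$ solves
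\begin{equation}\label{eq:W2}
\rho\,\d_tW_2-\Delta W_2+\nabla q=\lambda W_1-\rho\,\cP V,\qquad\div W_2=0.
\end{equation}

\subsubsection*{Step 4: Conclusion}
Let $t_0$ be the largest time such that $\dv=0$ almost everywhere on $(0,t_0)\times\R^2$, and suppose that $t_0<T$. Then $d$, $V$, $W_1$ and $W_2$ vanish before $t_0$. Take $\lambda$ so large that $I:=(t_0,t_0+\lambda^{-1})$ is contained in $(0,T)$. By the Cauchy-Schwarz inequality,
$$
\int_I|\lambda W_1|_0^2\,dt\le\int_I|\cP V|_0^2\,dt\le C\int_I|V|_0^2\,dt.
$$
We apply Proposition \ref{p:stokes} to \eqref{eq:W2} on $I$, and recall that $\dv=\cP V+\d_tW_2$. In view of \eqref{eq:V} and \eqref{eq:hardy}, we get
$$
\int_I|\dv|_0^2\,dt\le C\int_I|V|_0^2\,dt\le C\lambda^{-2/r}\int_I|\dv|_0^2\,dt,
$$
with $C$ independent of $\lambda$. For large $\lambda$, this forces $\dv=0$ on $I$, contrary to the definition of $t_0$. Hence $\dv\equiv0$, and $\dr\equiv0$ by \eqref{eq:dr}.\qed

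\section{The proof of optimality}\label{s:sharp}

Here $\rho_0$ is the checkerboard density of Theorem \ref{thm:sharp}. Unless otherwise stated, the weighted norms are those with $\kappa=\alpha$. We denote by $\Sigma_\ell$ the set of points at distance at most $\ell$ from the two diagonals $\{|x_1|=|x_2|\}$.

\subsubsection*{Step 1: The profile}
Let $H$ be the function such that $H(\theta+\pi)=-H(\theta)$ and
$$
H(\theta)=\left\{\begin{array}{ll}\cos(\alpha\theta)&\hbox{if }\ |\theta|\le\pi/4,\\[1ex]
\sqrt{M/m}\,\sin\bigl(\alpha(\pi/2-\theta)\bigr)&\hbox{if }\ |\theta-\pi/2|\le\pi/4.\end{array}\right.
$$
Since $\tan(\alpha\pi/4)=\sqrt{m/M}$, both $H$ and $\rho_0H'$ are continuous, and $(\rho_0H')'+\alpha^2\rho_0H=0$. In polar coordinates, set
$$
h:=|x|^\alpha H(\theta)\andf g:=-\alpha^{-1}|x|^\alpha\rho_0H'(\theta).
$$
These functions are in $H^1_{loc}$, they are harmonic in each of the four sectors, and
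\begin{equation}\label{eq:conj}
\rho_0\nabla^\perp h=\nabla g.
\end{equation}

Let $h^\sharp:=j_1*h$ and $g^\sharp:=j_1*g$. By the mean value property, they coincide with $h$ and $g$ outside $\Sigma_1$. Define
$$
U:=\nabla^\perp h^\sharp\andf U_n:=\nabla^\perp(\eta_nh^\sharp).
$$
We have $|h^\sharp|+|g^\sharp|\le C\jb x^\alpha$ and, uniformly in $n$,
\begin{equation}\label{eq:Un}
\begin{gathered}
|U_n|+|\nabla U_n|+|\nabla^2U_n|+|\nabla(\eta_ng^\sharp)|\le C\jb x^{\alpha-1}\quad\hbox{in }\ \R^2,\\
|\nabla^kU_n|\le C\jb x^{\alpha-1-k}\quad\hbox{outside }\ \Sigma_1,\quad k=1,2.
\end{gathered}
\end{equation}

\subsubsection*{Step 2: Flows that are forced far away}
Let $\rho_0^n$ be given by \eqref{eq:approx}. It equals $\rho_0$ on $B(0,3n)\setminus\Sigma_1$. The field
$$
f_n:=c'(t)\Bigl(h^\sharp\,\nabla^\perp\eta_n-\frac{g^\sharp}{\rho_0^n}\nabla\eta_n\Bigr)
$$
is smooth, supported in $\{n\le|x|\le2n\}$, and bounded by $C\eps_0n^{\alpha-1}$. Let $(\rho^n,v^n)$ be the solution given by Theorem \ref{thm:smooth} on $[0,1]$, with data $(\rho_0^n,0)$ and force $\rho^nf_n$.

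The field $u^n:=v^n-cU_n$ vanishes at $t=0$, and satisfies
\begin{equation}\label{eq:un}
\rho^nu^n_t-\Delta u^n+\nabla q^n=\cR_n-\rho^n\bigl(u^n\cdot\nabla u^n+c\,U_n\cdot\nabla u^n+c\,u^n\cdot\nabla U_n\bigr),
\end{equation}
where $q^n:=\Pi^n+c'\eta_ng^\sharp$ and
$$
\cR_n:=\Bigl(\rho^nf_n-c'\rho^nU_n+c'\nabla(\eta_ng^\sharp)\Bigr)+c\,\Delta U_n-c^2\rho^n\,U_n\cdot\nabla U_n.
$$

Suppose that no particle has moved by more than $1$ up to time $T$. Then $\rho^n=\rho_0^n=\rho_0$ on $B(0,2n)\setminus\Sigma_2$. By \eqref{eq:conj}, the first bracket in $\cR_n$ vanishes on that set, and it also vanishes outside $B(0,2n)$. Taking $\eps_0\le1$, we deduce from \eqref{eq:Un} that, on $[0,T]$,
\begin{equation}\label{eq:Rn}
|\cR_n|\le C\eps_0\Lambda\with\Lambda(x):=\jb x^{\alpha-1}1_{\Sigma_2}(x)+\jb x^{2\alpha-3}.
\end{equation}

We claim that
\begin{equation}\label{eq:Lambda}
\sup_y|\Lambda|_y<\infty\andf\lim_{|y|\to\infty}|\Lambda|_y=0.
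\end{equation}
The second term of $\Lambda$ is in $L_2$, so it has these properties. For the first one, we have to consider $\int_{\Sigma_2}\jb x^{2\alpha-2}\jb{x-y}^{-\alpha}dx$. As $2-\alpha>1$, the integral of $\jb{x-y}^{\alpha-2}$ over $\Sigma_2$ is bounded uniformly in $y$. H\"older's inequality with exponents $\frac{2-\alpha}{2-2\alpha}$ and $\frac{2-\alpha}\alpha$ thus gives a uniform bound. It also shows that the region $\{|x|\ge R\}$ contributes little when $R$ is large, uniformly in $y$. This proves \eqref{eq:Lambda}.

\subsubsection*{Step 3: Uniform bounds}
The function $T\mapsto E(u^n,T)$ is continuous and vanishes at $0$. Let $T\le1$ be such that $E(u^n,T)\le\sqrt{\eps_0}$. Since $H^2$ embeds in $L_\infty$ on unit balls,
$$
\sup_x\int_0^T\|v^n\|_{L_\infty(B(x,1))}\,dt\le C\sqrt{\eps_0}<1
$$
if $\eps_0$ is small enough. So no particle leaves the unit ball around its initial position, and \eqref{eq:Rn} holds on $[0,T]$. Moreover, $\|u^n\|_{ul}+\|cU_n\|_{ul}\le C\sqrt{\eps_0}$. Applying Proposition \ref{p:stokes} and \eqref{eq:prod} to \eqref{eq:un}, we get
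$$
E_y(u^n,T)+\biggl(\int_0^T|\nabla q^n|_y^2\,dt\biggr)^{1/2}\le C\eps_0|\Lambda|_y+C\sqrt{\eps_0}\,E_y(u^n,T).
$$
For small $\eps_0$, the last term is absorbed, whence
\begin{equation}\label{eq:final}
E_y(u^n,T)+\biggl(\int_0^T|\nabla q^n|_y^2\,dt\biggr)^{1/2}\le C\eps_0|\Lambda|_y.
\end{equation}
By \eqref{eq:Lambda}, this gives $E(u^n,T)\le C\eps_0<\sqrt{\eps_0}$. By continuity, \eqref{eq:final} holds with $T=1$.

\subsubsection*{Step 4: Passing to the limit}
We argue as in Step 3 of Section \ref{s:ex}. Since $f_n=0$ on $B(0,n)$, we obtain a weak solution of the unforced system \eqref{INS} with data $(\rho_0,0)$. It has the form
$$
v=c\,U+u,\qquad\Pi=-c'g^\sharp+q,
$$
where $(u,q)$ satisfies \eqref{eq:final}. In particular, $\|u(t)\|^2_{H^1(B(y,R))}\le CR^\alpha$ for $R\ge1$.

On the other hand, $|U|+|\nabla U|+|\nabla g^\sharp|\le C\jb x^{\alpha-1}$, and $U=\nabla^\perp h$ outside $\Sigma_1$. By homogeneity,
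$$
\int_{B(0,R)}|U|^2dx=\gamma R^{2\alpha}+o(R^{2\alpha})\with\gamma:=\int_{B(0,1)}|\nabla h|^2dx>0.
$$
This gives \eqref{eq:sharp1}, while \eqref{eq:sharp2} follows from \eqref{eq:Lambda} and \eqref{eq:final}.

\subsubsection*{Step 5: Integrability}
Let $p>p_*$. Then $U\in L_p$, and it remains to consider $u$.

If $\alpha<1/2$, then $\Lambda\in L_2$. Using \eqref{eq:unw} instead of Proposition \ref{p:stokes} in Step 3 shows that, for small $\eps_0$, we have $u\in L_\infty(0,1;H^1)\subset L_\infty(0,1;L_p)$.

If $\alpha\ge1/2$, choose $\kappa\in(\alpha,2\alpha)$ such that $\frac2p<1-2\alpha+\frac\kappa2\cdot$ For small $\eps_0$, Step 3 gives \eqref{eq:final} with that value of $\kappa$ as well. Hence
$$
\|u(t)\|^2_{L_p(B(y,1))}\le C\bigl(\Lambda^2*\jb\cdot^{-\kappa}\bigr)(y).
$$
Now, $\Lambda^2\in L_{s_1}$ if $\frac1{s_1}<2-2\alpha$, and $\jb\cdot^{-\kappa}\in L_{s_2}$ if $\frac1{s_2}<\frac\kappa2\cdot$ Our choice of $\kappa$ allows us to take $\frac1{s_1}+\frac1{s_2}=1+\frac2p\cdot$ By Young's inequality, the convolution is in $L_{p/2}$, and thus $u\in L_\infty(0,1;L_p)$. Theorem \ref{thm:sharp} is proved.\qed

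\appendix
\section{Two inequalities}

When $B=1/A$, the following lemma is the Wirtinger inequality of Piccinini and Spagnolo \cite{PS}. Other versions with two weights may be found in \cite{Ri}.

\begin{lem}\label{l:wirt}
Let $A$ and $B$ be measurable $2\pi$-periodic functions such that $(A,B)$ takes its values in the convex hull of $\{(\sigma,1/\sigma):m\le\sigma\le M\}$. Then any $2\pi$-periodic function $g\in H^1_{loc}(\R)$ with $\int_0^{2\pi}Ag\,d\theta=0$ satisfies
$$
\alpha^2\int_0^{2\pi}Ag^2\,d\theta\le\int_0^{2\pi}\frac{(g')^2}B\,d\theta.
$$
\end{lem}
\begin{proof}
The infimum $\lambda^2$ of the corresponding Rayleigh quotient is positive, and is attained by some $g\not\equiv0$ such that $(g'/B)'+\lambda^2Ag=0$. Setting $J:=g'/(\lambda B)$, we have
$$
g'=\lambda BJ\andf J'=-\lambda Ag.
$$
Let $\nu:=\sqrt{mM}$ and $K:=\sqrt{M/m}$. The vector $(J,\nu g)$ never vanishes, and its polar angle $\omega$ satisfies
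$$
\omega'=\lambda\bigl(\nu B\cos^2\omega+\nu^{-1}A\sin^2\omega\bigr)>0.
$$
By periodicity, $\omega$ increases by at least $2\pi$ over a period. The expression in brackets is linear in $(A,B)$. For $(A,B)=(\sigma,1/\sigma)$, it is convex in $\sigma$. So it is bounded by the larger of its values at $\sigma=m$ and $\sigma=M$, namely
$$
G(\omega):=\max\bigl(K\cos^2\omega+K^{-1}\sin^2\omega,\ K^{-1}\cos^2\omega+K\sin^2\omega\bigr).
$$
Therefore
$$
2\pi\lambda\ge\int_0^{2\pi}\frac{d\omega}{G(\omega)}=8\int_0^{\pi/4}\frac{d\omega}{K\cos^2\omega+K^{-1}\sin^2\omega}=8\arctan\frac1K\,,
$$
which means that $\lambda\ge\alpha$.
\end{proof}

The next lemma was used to control the pressure flux in Proposition \ref{p:stokes}.

\begin{lem}\label{l:flux}
Let $\chi_R$ and $A_R$ be defined by \eqref{eq:chi}. Let $\sigma$ be measurable with values in $[m,M]$, and let $\zeta\in H^1(A_R)$. There exists a constant $\bar\zeta$ such that
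\begin{gather}
\biggl|\int\sigma(\zeta-\bar\zeta)\nabla\zeta\cdot\nabla\chi_R\,dx\biggr|\le\Bigl(\frac1{2\alpha}+\frac\eps2\Bigr)\int\sigma|\nabla\zeta|^2R\,\d_R\chi_R\,dx+\frac M2\int_{A_R}|\nabla\zeta|^2dx,\label{eq:flux1}\\
\|\zeta-\bar\zeta\|_{L_2(A_R)}\le C_\eps R\,\|\nabla\zeta\|_{L_2(A_R)}.\label{eq:flux2}
\end{gather}
\end{lem}
\begin{proof}
Write $x=Re^s(\cos\theta,\sin\theta)$ with $0<s<\eps$. The function $k:=-\chi'$ is a probability density on $(0,\eps)$, and
$$
R\,\d_R\chi_R=k(s),\qquad|\nabla\zeta|^2dx=(\zeta_s^2+\zeta_\theta^2)\,ds\,d\theta,\qquad\nabla\zeta\cdot\nabla\chi_R\,dx=-k\,\zeta_s\,ds\,d\theta.
$$
Introduce the following functions of $\theta$:
$$
g:=\int_0^\eps k\zeta\,ds,\qquad A:=\int_0^\eps k\sigma\,ds\andf B:=\int_0^\eps\frac k\sigma\,ds.
$$
Define $\bar\zeta$ by the condition $\int A(g-\bar\zeta)\,d\theta=0$. The pair $(A,B)$ satisfies the assumption of Lemma \ref{l:wirt}. By the Cauchy-Schwarz inequality, $(g')^2\le B\int k\sigma\zeta_\theta^2\,ds$. Hence
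\begin{equation}\label{eq:A1}
\iint k\sigma(g-\bar\zeta)^2=\int A(g-\bar\zeta)^2\,d\theta\le\alpha^{-2}\iint k\sigma\zeta_\theta^2.
\end{equation}
Moreover, for almost every $\theta$ and all $s$,
\begin{equation}\label{eq:A2}
|\zeta(s,\theta)-g(\theta)|^2\le\eps\int_0^\eps\zeta_s^2\,ds.
\end{equation}
Inequality \eqref{eq:flux2} follows from \eqref{eq:A1} and \eqref{eq:A2}. Writing $\zeta-\bar\zeta=(g-\bar\zeta)+(\zeta-g)$, we also get
$$
\biggl|\iint k\sigma(\zeta-\bar\zeta)\zeta_s\biggr|\le\biggl(\frac1\alpha\Bigl(\iint k\sigma\zeta_\theta^2\Bigr)^{1/2}+\Bigl(M\eps\iint\zeta_s^2\Bigr)^{1/2}\biggr)\Bigl(\iint k\sigma\zeta_s^2\Bigr)^{1/2}.
$$
Applying Young's inequality to each of the two products gives \eqref{eq:flux1}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AGZ} H. Abidi, G. Gui and P. Zhang: On the global existence and uniqueness of solution to 2-D inhomogeneous incompressible Navier-Stokes equations in critical spaces, arXiv:2312.03990.
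\bibitem{Ca} C.P. Calder\'on: Existence of weak solutions for the Navier-Stokes equations with initial data in $L^p$, {\em Trans. Amer. Math. Soc.} {\bf 318} (1990), 179--200.
\bibitem{Da04} R. Danchin: Local and global well-posedness results for flows of inhomogeneous viscous fluids, {\em Adv. Differential Equations} {\bf 9} (2004), 353--386.
\bibitem{Da25} R. Danchin: Global well-posedness for two-dimensional inhomogeneous viscous flows with rough data via dynamic interpolation, {\em Anal. PDE} {\bf 18} (2025), 1231--1270.
\bibitem{DF} R. Danchin and F. Fanelli: The well-posedness issue for the density-dependent Euler equations in endpoint Besov spaces, {\em J. Math. Pures Appl.} {\bf 96} (2011), 253--278.
\bibitem{DM19} R. Danchin and P.B. Mucha: The incompressible Navier-Stokes equations in vacuum, {\em Comm. Pure Appl. Math.} {\bf 72} (2019), 1351--1385.
\bibitem{DM23} R. Danchin and P.B. Mucha: Compressible Navier-Stokes equations with ripped density, {\em Comm. Pure Appl. Math.} {\bf 76} (2023), 3437--3492.
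\bibitem{FL} P.G. Fern\'andez-Dalgo and P.G. Lemari\'e-Rieusset: Weighted energy estimates for the incompressible Navier-Stokes equations and applications to axisymmetric solutions without swirl, arXiv:2010.00868.
\bibitem{GM} G.P. Galdi and P. Maremonti: A uniqueness theorem for viscous fluid motions in exterior domains, {\em Arch. Ration. Mech. Anal.} {\bf 91} (1986), 375--384.
\bibitem{GR} G.P. Galdi and S. Rionero: On the best conditions on the gradient of pressure for uniqueness of viscous flows in the whole space, {\em Pacific J. Math.} {\bf 104} (1983), 77--83.
\bibitem{GP} I. Gallagher and F. Planchon: On global infinite energy solutions to the Navier-Stokes equations in two dimensions, {\em Arch. Ration. Mech. Anal.} {\bf 161} (2002), 307--337.
\bibitem{Ga} T. Gallay: Infinite energy solutions of the two-dimensional Navier-Stokes equations, arXiv:1411.5156.
\bibitem{GMS} Y. Giga, S. Matsui and O. Sawada: Global existence of two-dimensional Navier-Stokes flow with nondecaying initial velocity, {\em J. Math. Fluid Mech.} {\bf 3} (2001), 302--315.
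\bibitem{HSWZ} T. Hao, F. Shao, D. Wei and Z. Zhang: Global well-posedness of inhomogeneous Navier-Stokes equations with bounded density, arXiv:2406.19907.
\bibitem{Ho95} D. Hoff: Global solutions of the Navier-Stokes equations for multidimensional compressible flow with discontinuous initial data, {\em J. Differential Equations} {\bf 120} (1995), 215--254.
\bibitem{Ho06} D. Hoff: Uniqueness of weak solutions of the Navier-Stokes equations of multidimensional, compressible flow, {\em SIAM J. Math. Anal.} {\bf 37} (2006), 1742--1760.
\bibitem{HPZ} J. Huang, M. Paicu and P. Zhang: Global solutions to 2-D inhomogeneous Navier-Stokes system with general velocity, arXiv:1212.3916.
\bibitem{LS} O.A. Ladyzhenskaya and V.A. Solonnikov: Unique solvability of an initial and boundary value problem for viscous incompressible nonhomogeneous fluids, {\em J. Soviet Math.} {\bf 9} (1978), 697--749.
\bibitem{Li} P.-L. Lions: {\em Mathematical Topics in Fluid Mechanics, Vol. 1: Incompressible Models}, Oxford University Press, 1996.
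\bibitem{PZZ} M. Paicu, P. Zhang and Z. Zhang: Global unique solvability of inhomogeneous Navier-Stokes equations with bounded density, {\em Comm. Partial Differential Equations} {\bf 38} (2013), 1208--1234.
\bibitem{PS} L.C. Piccinini and S. Spagnolo: On the H\"older continuity of solutions of second order elliptic equations in two variables, {\em Ann. Scuola Norm. Sup. Pisa} {\bf 26} (1972), 391--402.
\bibitem{PT} C. Prange and J. Tan: Free boundary regularity of vacuum states for incompressible viscous flows in unbounded domains, preprint, 2023.
\bibitem{Ri} T. Ricciardi: A sharp weighted Wirtinger inequality, arXiv:math/0501044.
\bibitem{Sk} S. \v Skondri\'c: Inhomogeneous 2D Navier-Stokes equations: existence, uniqueness, stability, continuity in time and energy conservation of weak solutions, arXiv:2504.16638.
\bibitem{St} E.M. Stein: {\em Harmonic Analysis}, Princeton University Press, 1993.
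\bibitem{Ze} S. Zelik: Infinite energy solutions for damped Navier-Stokes equations in $\R^2$, {\em J. Math. Fluid Mech.} {\bf 15} (2013), 717--745.
\end{thebibliography}
\end{document}
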